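\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage[margin=1in]{geometry}

\newtheorem{Th}{Theorem}
\renewcommand{\theTh}{\Alph{Th}}
\newtheorem{Cr}[Th]{Corollary}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Defi}[Thm]{Definition}
\newtheorem{Hyp}[Thm]{Hypotheses}
\numberwithin{equation}{section}
\newenvironment{enuma}{\begin{enumerate}[{\rm(a)}]}{\end{enumerate}}

\newcommand{\calf}{\mathcal{F}}
\newcommand{\cale}{\mathcal{E}}
\newcommand{\calc}{\mathcal{C}}
\newcommand{\calg}{\mathcal{G}}
\newcommand{\calk}{\mathcal{K}}
\newcommand{\caln}{\mathcal{N}}
\newcommand{\calr}{\mathcal{R}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bS}{\mathbf{S}}
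\newcommand{\bT}{\mathbf{T}}
\newcommand{\bU}{\mathbf{U}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\nsg}{\trianglelefteq}
\newcommand{\gen}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\smallskip\noindent\textbf{#1}\ }
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\IBr}{IBr}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Syl}{Syl}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title{Realizability of fusion systems of blocks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Each $p$-block of a finite group determines a saturated fusion system over its defect group. It has long been conjectured that this is always the fusion system of some finite group over a Sylow $p$-subgroup. We prove the conjecture for all primes. As a consequence, a saturated fusion system is tamely realized by a finite group as soon as some normal subsystem containing its components comes from a block. For principal blocks, this is the main theorem of Broto, M\o{}ller, Oliver, and Ruiz on realizability and tameness. The proofs use their theorem, the classification of finite simple groups, and the known classification of unipotent blocks.
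\end{abstract}

\maketitle

\section*{Introduction}

Fix a prime $p$ and an algebraically closed field $k$ of characteristic $p$. A finite group $G$ with Sylow $p$-subgroup $S$ gives rise to a saturated fusion system $\calf_S(G)$. Saturated fusion systems of this form are called \emph{realizable}, and the others \emph{exotic}. More generally, each block $b$ of $kG$ gives rise to a saturated fusion system $\calf(G,b)$ over a defect group of $b$, and this is $\calf_S(G)$ when $b$ is the principal block.

Broto, M\o{}ller, Oliver, and Ruiz \cite{BMOR} proved that a saturated fusion system $\calf$ is realizable if its components lie in a realizable normal subsystem. They also showed that $\calf$ is then \emph{tamely realized}: the group $G$ can be chosen so that the natural map from $\Out(G)$ to the outer automorphism group of its centric linking system is split surjective. Henke and Lynd \cite{HL} later derived from this a necessary and sufficient condition for realizability. In both papers, the hypothesis concerns subsystems that come from principal blocks. We show that arbitrary blocks can be allowed.

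\begin{Th}\label{ThA}
Let $\calf$ be a saturated fusion system over a finite $p$-group, for any prime $p$. Assume that the components of $\calf$ all lie in a normal subsystem $\cale\nsg\calf$ that is the fusion system of a $p$-block of a finite group. Then $\calf$ is tamely realized by a finite group.
\end{Th}

In view of \cite{BMOR}, Theorem \ref{ThA} is equivalent to its special case $\cale=\calf$, and this is what most of the paper is about.

\begin{Th}\label{ThB}
For each prime $p$, the fusion system of each $p$-block of each finite group is realizable.
\end{Th}

Thus every exotic fusion system is also \emph{block-exotic}. This settles the conjecture discussed in \cite[\S\,IV.7.1]{AKO} and \cite[Chapter 9]{Cr}. Together with \cite[Corollary B]{BMOR}, it gives:

\begin{Cr}\label{CrC}
A saturated fusion system is realizable if each of its components is the fusion system of a block.
\end{Cr}

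Earlier work on the conjecture is of two kinds. First, particular exotic systems were shown not to come from blocks. This was done for the Benson--Solomon systems by Kessar \cite{K} and Craven \cite[Chapter 9]{Cr}, for the Ruiz--Viruel systems by Kessar and Stancu \cite{KS}, and for other families by Serwene \cite{Se1} and by Liao and Liu \cite{LL}. The reductions to quasisimple groups used there impose conditions on strongly closed subgroups; see also \cite{Se2}. Second, the subpairs of many blocks of finite reductive groups were described by Brou\'e \cite{Br}, Fong and Srinivasan \cite{FS}, Cabanes and Enguehard \cite{CE1}, and Enguehard \cite{E2}, under restrictions on $p$. Bonnaf\'e, Dat, and Rouquier \cite{BDR} reduced the local structure of such blocks to the isolated case, and we use their theorem repeatedly.

There are three main difficulties in proving Theorem \ref{ThB}. The first is that the fusion system of a block of a normal subgroup need not be contained in that of a covering block. We show that components are nonetheless preserved in the situations that we need. The second is to identify fusion systems of isolated blocks, including those at bad primes. Here we compare fusion systems by means of one centralizer and one torus normalizer. The third is that for $p\ge5$, fusion systems of classical groups can have exotic components \cite{Ru,OR}. A block of an almost simple group could thus be exotic just because it has lost some $p'$-automorphisms that were present in the block it covers. We bound this loss by counting orbits of characters in a cyclic block.

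Sections \ref{s:fus} and \ref{s:blocks} contain the general results on fusion systems and blocks, ending with the reduction to almost simple groups. Groups of Lie type in characteristic different from $p$ are studied in Sections \ref{s:odd} and \ref{s:bad}, and the other quasisimple groups in Section \ref{s:other}. The theorems are proved in Section \ref{s:main}. The classification of finite simple groups is assumed throughout.

\smallskip
\noindent\textbf{Notation:}
We follow \cite{AKO} for fusion systems, and write $\calf_p(G)$ for the fusion system of $G$ over an unspecified Sylow $p$-subgroup. Blocks are primitive central idempotents of group algebras over $k$. We set $GL_n^+=GL_n$ and $GL_n^-=GU_n$, and identify signs with $\pm1$. For $r\mid m\mid(p-1)$, the group $G(m,r,n)\le GL_n(\Z/p^a)$ consists of the monomial matrices whose nonzero entries are $m$-th roots of unity with product an $(m/r)$-th root of unity.

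\section{Fusion systems}\label{s:fus}

In this section, we reduce questions of realizability to systems with just one component, and give two criteria for comparing fusion systems.

\subsection{Components and realizability}

By a \emph{simple component} of $\calf$, we mean a system $\calc/Z(\calc)$, where $\calc$ is a component of $\calf$. Up to isomorphism, the simple components do not change when $\calf$ is replaced by $O^p(\calf)$, by $O^{p'}(\calf)$, or by a central quotient \cite[Lemmas 4.2 and 4.3]{BMOR}. Those of a direct product are those of its factors. A fusion system over an abelian group has none.

\begin{Thm}\label{t:known}
Let $\calf$ be a saturated fusion system over $S$.
\begin{enuma}
\item \textup{(\cite[Theorems A and C]{BMOR})} If some realizable normal subsystem of $\calf$ contains all of its components, then $\calf$ is tamely realized by a finite group.
\item \textup{(\cite[Theorem 1]{HL})} $\calf$ is realizable if and only if each of its components has the form $O^{p'}(\cale)$ for a realizable subnormal subsystem $\cale$ of $\calf$.
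\item \textup{(\cite{OR}, \cite[Theorem 4.5]{BMOR})} Assume that $\calf=\calf_p(K)$ for a simple group $K$, and that $\calf$ has a component $\calc$. Then $\calc=O^{p'}(\calf)$. Either $\calc$ is realizable, or else $p\ge5$, $\calc$ is simple, and $K$ is a classical group over a field of order $q\not\equiv0,\pm1\pmod p$.
\item \textup{(\cite{AOV2,O,RV})} Assume that $\calf$ is simple. It is realizable if $p=2$ and $S$ has order at most $2^9$ or sectional rank at most $4$, and also if $p=3$ and $|S|\le27$.
\end{enuma}
\end{Thm}

In the exceptional case of (c), the Sylow $p$-subgroups of $K$ are nonabelian, and so the underlying algebraic group has rank at least $2p\ge10$.

\begin{Prop}\label{p:onecomp}
Let $\calf$ be an exotic fusion system over $S$. Assume that $C_\calf(Q)/Z(Q)$ is realizable for each fully centralized subgroup $1\ne Q\le S$. Then $O_p(\calf)=1$, and $\calf$ has exactly one component.
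\end{Prop}

\begin{proof}
Central extensions of realizable systems are realizable \cite[Corollary 6.14]{BCGLO}, so $C_\calf(Q)$ is realizable for each such $Q$. The subsystem $C_\calf(O_p(\calf))$ is normal in $\calf$ and contains all components \cite[9.9]{A}. Hence $O_p(\calf)=1$ by Theorem \ref{t:known}(a). So the components $\calc_1,\dots,\calc_r$ of $\calf$ are simple, and $r\ge1$. Assume that $r\ge2$, and let $U_i$ be the underlying group of $\calc_i$.

By \cite[Proposition 4.15]{BMOR}, there is $\caln\nsg\calf$ over $N=\bigcap_iN_S(U_i)$ in which $E(\calf)$ and each $\calc_i$ are normal. It is generated by those $\varphi\in\Hom_\calf(P,N)$, for $P\le N$, such that $1\ne\varphi(P\cap U_i)\le U_i$ for all $i$. Set $\calr=\calc_2\cdots\calc_r$ and $R=U_2\cdots U_r$. Then $\calr\nsg\caln$ by \cite[Lemma 2.4]{BMOR}.

Each $\calf$-conjugate of $R$ is an $\Aut_\calf(N)$-conjugate. It is the product of all but one of the $U_i$, so its centralizer lies in $N$. Hence $R$ is fully centralized in $\calf$. Each $C_\calf(R)$-centric subgroup meets $U_1\nsg C_S(R)$ nontrivially. Since morphisms in $\calf$ permute the factors $U_i$ by the Frattini condition for $E(\calf)$, Alperin's fusion theorem shows that $C_\calf(R)=C_\caln(R)$.

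The subsystem $C_\caln(\calr)$ is normal in $\caln$ and has $p$-power index in $C_\caln(R)$ \cite{He}. So it is realizable, and has $\calc_1$ as a component. By Theorem \ref{t:known}(b), it has a realizable subnormal subsystem $\cale_1$ with $O^{p'}(\cale_1)=\calc_1$, and $\cale_1$ is subnormal in $\calf$. The same applies to each $\calc_i$. So $\calf$ is realizable by Theorem \ref{t:known}(b), a contradiction.
\end{proof}

\subsection{Comparison of fusion systems}

The idea here is familiar from the theory of $p$-compact groups, where one compares centralizers and normalizers of maximal tori.

\begin{Defi}\label{d:linear}
Assume that $p$ is odd. Let $\calk$ be a fusion system over $D$, and fix $A\le D$. The pair $(\calk,A)$ is \emph{linear} if $\calk$ can be identified with the fusion system of a group
\[ A_0\times\textstyle\prod_iGL_{n_i}^{\eps_i}(q_i)\qquad(A_0\text{ abelian},\quad q_i\equiv\eps_i\!\!\pmod p) \]
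so that $A$ is the Sylow $p$-subgroup of the product of $A_0$ and the diagonal tori.
\end{Defi}

For a linear pair, each elementary abelian subgroup of $D$ is $\calk$-conjugate into $A$. Also, $H^1(\Aut_\calk(A);A)=0$ by Shapiro's lemma, since symmetric groups have no quotient of order $p$. Finally, $D/A$ acts faithfully on $\Omega_1(A)$ and permutes a basis. By the count in the proof of \cite[Lemma 4.4]{BMOR}, $\Omega_1(A)$ is therefore the only elementary abelian subgroup of $D$ of its rank. So $A=C_D(\Omega_1(A))$ is characteristic in $D$, and is weakly closed in every fusion system over $D$.

\begin{Lem}\label{l:compare}
Let $\calf_1$ and $\calf_2$ be saturated fusion systems over $D$, and let $A=C_D(A)$ be weakly closed in both. Set $W_i=\Aut_{\calf_i}(A)$. Assume that $W_2\le W_1$, and that $C_{\calf_1}(Z)=C_{\calf_2}(Z)=\calk$ for some $Z\le Z(D)$.
\begin{enuma}
\item If $Z\le P\le D$, $\varphi\in\Hom_{\calf_i}(P,D)$, and $\varphi(Z)$ is $\calk$-conjugate into $A$, then $\varphi$ lies in $\gen{\calk,N_{\calf_i}(A)}$.
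\item For $\delta\in Z^1(\Aut_\calk(A);A)$, define $\alpha_\delta\in\Aut(D)$ by $\alpha_\delta(x)=\delta(c_x)x$. Assume that each $\alpha_\delta$ preserves $\calk$. Then after replacing $\calf_2$ by its image under some $\alpha_\delta$, we have $N_{\calf_2}(A)\le N_{\calf_1}(A)$, with equality if $W_1=W_2$.
\item If $(\calk,A)$ is linear, $Z=\Omega_1(Z(D))$, and $W_2\nsg W_1$, then $\calf_2$ is a subsystem of index prime to $p$ in $\calf_1$. The two are equal if $W_1=W_2$.
\end{enuma}
\end{Lem}

\begin{proof}
\textbf{(a)} Choose $\psi_1\in\Hom_\calk(C_D(\varphi(Z)),D)$ such that $Z'=\psi_1\varphi(Z)$ is fully centralized in $\calk$. Some subgroup of $A$ is $\calk$-isomorphic to $Z'$, and this isomorphism extends to $A$. Since $A$ is weakly closed, $Z'\le A$. The inverse of $\psi_1\varphi|_Z$ extends to some $\psi_2\in\Hom_{\calf_i}(C_D(Z'),D)$, and $\psi_2$ lies in $N_{\calf_i}(A)$ since $A\le C_D(Z')$. Finally, $\psi_2\psi_1\varphi$ lies in $\calk$.

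\step{(b)} Let $M_i\ge D$ be a model for $N_{\calf_i}(A)$: an extension of $A$ by $W_i$. Both groups $C_{M_i}(Z)$ are models for $N_\calk(A)$. So there is an isomorphism $\beta\colon C_{M_2}(Z)\to C_{M_1}(Z)$ that is the identity on $D$ \cite[Theorem III.5.10]{AKO}. The two extension classes in $H^2(W_2;A)$ agree on the Sylow subgroup $D/A$, and hence are equal. So there is an embedding $\phi\colon M_2\to M_1$ inducing the identity on $A$ and on $W_2$. Then $\phi^{-1}\beta$ is given by a cocycle $\delta$, and $\phi|_D=\alpha_\delta^{-1}$. After we replace $\calf_2$ by its image under $\alpha_\delta^{-1}$, the group $\phi(M_2)\le M_1$ is a model for $N_{\calf_2}(A)$.

\step{(c)} Each $\alpha_\delta$ is now inner, so we can take $M_2\nsg M_1$ without changing $\calf_2$. By (a), $\calf_i=\gen{\calk,\calf_D(M_i)}$. The group $\Aut_{\calf_1}(D)$ normalizes $\calk$ and $\calf_D(M_2)$, and by the Frattini argument, it generates $\calf_1$ together with $\calf_2$. So $\calf_2$ is weakly normal in $\calf_1$, and has index prime to $p$ by \cite[Lemma 1.26]{AOV1}.
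\end{proof}

\begin{Lem}\label{l:control}
Let $\calf_2\le\calf_1$ be saturated fusion systems over $D$, and fix $z\in Z(D)$. If $C_{\calf_1}(z)=C_{\calf_2}(z)$ and $z^{\calf_1}=z^{\calf_2}$, then $\calf_1=\calf_2$.
\end{Lem}

\begin{proof}
Assume that $z\in P$ and $\varphi\in\Hom_{\calf_1}(P,D)$. There is $\psi\in\Hom_{\calf_2}(C_D(\varphi(z)),D)$ with $\psi\varphi(z)=z$. Then $\psi\varphi$ lies in $\calf_2$, and hence so does $\varphi$. Now apply Alperin's fusion theorem.
\end{proof}

\section{Blocks and normal subgroups}\label{s:blocks}

Let $(D,e_D)$ be a maximal subpair for a block $b$ of $G$. For $Q\le D$, let $e_Q$ be the block of $C_G(Q)$ such that $(Q,e_Q)\le(D,e_D)$. The morphisms in $\calf=\calf(G,b)$ are the conjugations $c_g$, defined on subgroups $Q$, such that ${}^g(Q,e_Q)\le(D,e_D)$. We use the following standard facts (see \cite[Part IV]{AKO}, \cite{K}, and \cite{Li}).

\begin{enumerate}[{\rm(B1)}]
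\item If $Q$ is fully centralized, then $C_\calf(Q)=\calf(C_G(Q),e_Q)$.
\item If $Z\le Z(G)$ and $b$ has nonzero image $\bar b$ in $k[G/Z]$, then $\calf(G/Z,\bar b)\cong\calf/O_p(Z)$.
\item If $b$ covers a block $c$ of $N\nsg G$, then its Fong--Reynolds correspondent in the stabilizer of $c$ has the same fusion system. Its subpairs $(Q,e'_Q)$ satisfy $e_Qe'_Q=e'_Q$.
\item If in addition $c$ is $G$-stable and of defect zero, then $\calf$ is the fusion system of a block of a central $p'$-extension of $G/N$.
\end{enumerate}

The graded algebra in the next proof is taken from Dade's theory of block extensions \cite{Da}.

\begin{Lem}\label{l:normal}
Let $b$ be a block of $G$ covering a block $c$ of $N\nsg G$. There are maximal subpairs $(D,e_D)$ for $b$ and $(T,f_T)$ for $c$, with $T=D\cap N$, such that $e_Q$ covers $f_Q$ for each $Q\le T$. The corresponding fusion systems $\calf$ and $\cale$ have the following properties.
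\begin{enuma}
\item If $G/N$ is a $p$-group, then $\cale$ is normal of $p$-power index in $\calf$.
\item If $G/N$ is a $p'$-group, then $O^{p'}(\cale)=O^{p'}(\calf)$.
\item If $C_G(Q)\le N$ for each $\cale$-centric subgroup $Q$, then $\cale\nsg\calf$.
\item If $G/N$ is solvable, then $\cale$ and $\calf$ have the same simple components, and $O_p(\calf)=1$ implies $O_p(\cale)=1$.
\end{enuma}
\end{Lem}

\begin{proof}
By (B3), we can assume that $c$ is $G$-stable. Then $T=D\cap N$ is a defect group of $c$. Let $f_T$ be a block of $C_N(T)$ covered by $e_T$. Choose primitive idempotents $j\in(kN)^T$ and $i=ij=ji\in(kG)^T$ such that $\Br_T(j)f_T\ne0$ and $\Br_T(i)e_T\ne0$. Then $\Br_Q(i)e_Qf_Q=\Br_Q(i)\ne0$ for each $Q\le T$, so $e_Q$ covers $f_Q$.

Let $\calg$ be the fusion system over $T$ whose morphisms are the $c_g$, for $g\in G$, that preserve the pairs $(Q,f_Q)$. The blocks covered by $e_Q$ are $C_G(Q)$-conjugate. Hence $\calg$ contains every morphism in $\calf$ between subgroups of $T$.

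\step{(a)} Here $e_Q$ is the only block covering $f_Q$, so $\cale\le\calf$. For $Q\le T$, we have $O^p(\Aut_\calf(Q))\le O^p(\Aut_\calg(Q))\le\Aut_\cale(Q)$, and the hyperfocal subgroup of $\calf$ lies in $D\cap O^p(G)\le T$. So $\cale$ has $p$-power index, and is normal by \cite[Theorem I.7.4]{AKO}.

\step{(b)} Now $T=D$, the system $\calg$ is saturated \cite[\S3]{KS}, and $\cale$ has index prime to $p$ in $\calg$. It suffices to show that $\calf$ also has index prime to $p$ in $\calg$. This holds if each $p$-element $x\in N_N(Q,f_Q)$ fixes $e_Q$.

Set $K=C_N(Q)$, and let $C$ be the stabilizer of $f_Q$ in $C_G(Q)$. The centralizer $R$ of $K$ in $kCf_Q$ is graded by $C/K$, and $R_1=Z(kKf_Q)$ is local. The nonunits in each homogeneous part $R_g$ form a subspace $J_g$ of codimension at most one, and $J=\bigoplus J_g$ is a nilpotent ideal. Since $[x,C]\le K$, the element $x$ preserves each $R_g$. Being a $p$-element, it acts trivially on $R/J$, and so fixes each central idempotent of $R$. In particular, it fixes the Fong--Reynolds correspondent $e_Qf_Q$ of $e_Q$, and hence fixes $e_Q$.

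\step{(c)} We have $e_Q=f_Q$ for $\cale$-centric $Q$, so $\cale\le\calf$ by Alperin's fusion theorem. The group $N_G(T,e_T)=N_G(T,f_T)$ normalizes $\cale$, and $G=N\cdot N_G(T,f_T)$. This gives the invariance and Frattini conditions. The extension condition holds since $C_D(T)\le T$.

\step{(d)} This follows by induction from (a) and (b). For the last assertion, use \cite[Lemma 2.3(b)]{BMOR} and the inclusion $O_p(\cale)\le O_p(O^{p'}(\cale))$.
\end{proof}

The next lemma is in the spirit of Feit's comparison of Brauer trees under normal inclusions \cite{Fe}. It will be needed in Section \ref{s:main}.

\begin{Lem}\label{l:cyclic}
Let $d$ be a block of $K$ with nontrivial cyclic defect groups. For $i=1,2$, assume that $K\nsg M_i$ has index prime to $p$, and let $B_i$ be a block of $M_i$ covering $d$, with inertial index $m_i$. Let $\Gamma\le\Aut(K)$ be generated by the actions of the stabilizers of $d$ in $M_1$ and $M_2$. Then $\Gamma$ has at most $\gcd(m_1,m_2)$ orbits on $\IBr(d)$.
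\end{Lem}

\begin{proof}
By Green's walk around the Brauer tree \cite{Gre}, there is a nonprojective indecomposable $d$-module $U$ such that each simple $d$-module is the head of $\Omega^{2j}U$ for some $j$. Let $V$ be an indecomposable summand of $B_i\Ind_K^{M_i}U$. Then $V|_K$ is a sum of conjugates of $U$. Also, $\Omega^{2m_i}V\cong V$, since $B_i$ is a cyclic block. So $\Omega^{2m_i}U$ is $\Gamma$-conjugate to $U$. The integers $j$ such that $\Omega^{2j}U$ is $\Gamma$-conjugate to $U$ form a group, and this group thus contains $\gcd(m_1,m_2)$.
\end{proof}

By a \emph{minimal counterexample}, we mean a pair $(G,b)$ such that $\calf(G,b)$ is exotic and $(|G:Z(G)|,|G|)$ is lexicographically as small as possible.

\begin{Prop}\label{p:minimal}
Let $(G,b)$ be a minimal counterexample, and set $\calf=\calf(G,b)$. Then $O_p(\calf)=1$, and $\calf$ has a unique component $\calc$, which is simple and exotic. Also, $p\nmid|Z(G)|$, $F^*(G)=Z(G)L$ for a quasisimple group $L$, and $\calc$ is a simple component of $\calf(L,c)$ for the block $c$ of $L$ covered by $b$.
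\end{Prop}

\begin{proof}
The first assertion follows from (B1), (B2), Proposition \ref{p:onecomp}, and Theorem \ref{t:known}(a). In particular, $O_p(G)=1$. By (B3), $b$ covers only one block of each normal subgroup. By (B4), this block has defect zero only if the subgroup is central. So $F^*(G)=Z(G)L_1\cdots L_r$, where $r\ge1$ and the $L_i$ are the components of $G$, and the corresponding block $c_i$ of $L_i$ has defect group $D\cap L_i\ne1$.

Set $N=\bigcap_iN_G(L_i)$, and let $\cale$ be the fusion system, over $T=D\cap N$, of the block of $N$ covered by $b$. An $\cale$-centric subgroup $Q$ contains $Z(T)$, and so contains a noncentral element of each $L_i$. Thus $C_G(Q)\le N$, and $\cale\nsg\calf$ by Lemma \ref{l:normal}(c). It follows that $O_p(\cale)=1$, and that $\calc$ is the unique component of $\cale$.

The group $N/L_1\cdots L_r$ is solvable by the Schreier conjecture. By Lemma \ref{l:normal}(d), the product $\prod_i\calf(L_i,c_i)$ has no nontrivial normal $p$-subgroup, and has just one component, isomorphic to $\calc$. Each factor contributes a component, so $r=1$.
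\end{proof}

\section{Alternating groups, sporadic groups, and related cases}\label{s:other}

We now look at those quasisimple groups that can be handled without Deligne--Lusztig theory.

\begin{Lem}\label{l:alt}
Set $G=\Sigma_n$ if $p=2$, and $G=2.A_n$ if $p$ is odd. For each block $b$ of $G$, the simple components of $\calf(G,b)$ are those of $\calf_p(A_{pw})$ for some $w$.
\end{Lem}

\begin{proof}
Let $G_1$ and $G_2$ be the subgroups of elements supported on $\{1,\dots,pw\}$ and on its complement, respectively. They commute. For suitable $w$, a Sylow $p$-subgroup $D$ of $G_1$ is a defect group of $b$ (see \cite{Ca} for faithful blocks).

Let $Q\le D$ be $p$-centric in $G_1$. Since $Q\ge Z(D)$, it has no fixed point in $\{1,\dots,pw\}$. So its centralizer in $\Sigma_{pw}$ is a product of wreath products $P_i\wr\Sigma_{n_i}$, where the $P_i$ are nontrivial $p$-groups. Since $Q$ is $p$-centric, $n_i=1$ for each $i$, and $C_G(Q)=Z(Q)\times G_2$. Hence $e_Q\in kG_2$, and $G_1$ fixes $e_Q$. By Alperin's fusion theorem,
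\[ \calf_D(G_1)\le\calf(G,b)\le\calf_D(\Sigma_n)=\calf_D(\Sigma_{pw}), \]
and the first of these systems has index prime to $p$ in the last.
\end{proof}

Recall that a group $X$ has \emph{characteristic $p$} if $C_X(O_p(X))\le O_p(X)$.

\begin{Lem}\label{l:charp}
Let $L$ be a central $p'$-extension of $\bar L$. Assume that some element $z$ of order $p$ in the center of a Sylow $p$-subgroup of $\bar L$ has centralizer of characteristic $p$. Let $c$ be a block of $L$ with defect group $D$, and let $x\in Z(D)$ have order $p$. If $D\in\Syl_p(C_L(x))$, and in particular if $C_{\bar L}(x)$ has characteristic $p$, then $D\in\Syl_p(L)$ and $\calf(L,c)=\calf_D(L)$.
\end{Lem}

\begin{proof}
Assume that $C_{\bar L}(y)$ has characteristic $p$, for some $p$-element $y$. Then so does $C_{\bar L}(Q)$ for each $p$-subgroup $Q$ with $y\in Z(Q)$. So the blocks of $C_L(Q)$ lie in $kZ(L)$ and have full defect.

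If $D\in\Syl_p(C_L(x))$, then $D$ contains the center of a Sylow $p$-subgroup of $L$, and hence contains a conjugate of $z$. The above remark, with $y=z$, shows that $D\in\Syl_p(L)$. It also shows that $\Br_Q(c)$ is a single block whenever $Z(D)\le Q\le D$. Now apply Alperin's fusion theorem.
\end{proof}

From now on, a \emph{Frobenius map} is always one that defines a rational structure over a finite field. The maps that define the Suzuki and Ree groups are thus excluded.

\begin{Prop}\label{p:other}
Let $L$ be quasisimple, with $p\nmid|Z(L)|$. Assume that $L$ is not a quotient of $\bG^F$ for any simply connected simple algebraic group $\bG$ in characteristic different from $p$ with Frobenius map $F$. Then for each block $c$ of $L$, all simple components of $\calf(L,c)$ are realizable.
\end{Prop}

\begin{proof}
Set $\bar L=L/Z(L)$, and let $D$ be a defect group of $c$. By Theorem \ref{t:known}(d), we can assume that $D$ is nonabelian, that $|D|>2^9$ if $p=2$, and that $|D|>27$ if $p=3$. This excludes $A_6$ and $A_7$, and the other alternating groups are covered by Lemma \ref{l:alt} and Theorem \ref{t:known}(c). In the remaining cases, we show that $\calf(L,c)=\calf_p(L)$. The result then follows from Theorem \ref{t:known}(c).

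If $\bar L$ is of Lie type in characteristic $p$, including ${}^2F_4(2)'$ when $p=2$, then Lemma \ref{l:charp} applies by the Borel--Tits theorem. In particular, defect groups for such groups are trivial or Sylow. For Suzuki and Ree groups in other characteristics, nonabelian Sylow subgroups occur only for ${}^2F_4(q)'$ and $p=3$, and then only the principal block has nonabelian defect groups \cite{Ma}.

This leaves the sporadic groups and the groups with exceptional Schur multiplier \cite[Table 6.1.3]{GLS3}. By our assumptions on $D$, the latter occur only when $p=3$ and $\bar L$ is one of
\[ U_6(2),\quad Sp_6(2),\quad \Omega_8^+(2),\quad F_4(2),\quad {}^2E_6(2). \]
The facts about centralizers used below are taken from \cite[Tables 5.3]{GLS3} and \cite{Atlas}.

\step{Case 1: $p$ is odd.} In each of these groups, there is an element $z$ as in Lemma \ref{l:charp}. For each $x$ of order $p$, the group $C_{\bar L}(x)$ has characteristic $p$ or has $\gen{x}$ as a direct factor, with the following exceptions for $p=3$:
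\[
\begin{array}{c|ccccc}
\bar L & Suz & Ly & Co_1 & Co_1 & M\\ \hline
C_{\bar L}(x) & 3.U_4(3) & 3.McL & 3^2.U_4(3).2^2 & 3.Suz & 3.Fi_{24}'
\end{array}
\]
Choose $x\in Z(D)\cap[D,D]$ of order $p$. Then $\gen{x}$ is not a direct factor of its centralizer. So Lemma \ref{l:charp} applies, unless $x$ is in the table and $D$ is a non-Sylow defect group of a block of $C_L(x)$. We show that this forces $|D|\le27$.

In $U_4(3)$ and $McL$, all centralizers of elements of order $3$ have characteristic $3$. So non-Sylow defect groups in their central $3'$-extensions are trivial. In $Suz$ and $Fi_{24}'$, the centralizers that are not of characteristic $3$ are
\[ 3.U_4(3),\quad 3^2\times A_6,\quad 3\times P\Omega_8^+(3){:}3,\quad 3^2\times G_2(3). \]
Their nonabelian composition factors are of Lie type in characteristic $3$. By Lemma \ref{l:charp}, non-Sylow defect groups in central $3'$-extensions of $Suz$ and $Fi_{24}'$ thus have order at most $9$. So $|D|\le27$ in all cases.

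\step{Case 2: $p=2$.} Nonprincipal $2$-blocks of sporadic simple groups have defect groups of order at most $2^7$ \cite{La}. So we can assume that $L$ is $3.Suz$, $3.Fi_{22}$, or $3.Fi_{24}'$. Again there is an element $z$ as in Lemma \ref{l:charp}. The only involution centralizers in $\bar L$ not of characteristic $2$ are, respectively, $(2^2\times L_3(4)).2$, $2.U_6(2)$, and $2.Fi_{22}.2$. As in Case 1, non-Sylow defect groups have order at most $8$, $2$, and $8$. So $D$ is a Sylow subgroup, and Lemma \ref{l:charp} applies.
\end{proof}

\section{Finite reductive groups at odd primes}\label{s:odd}

In this section and the next, boldface letters denote algebraic groups in characteristic different from $p$, with a Frobenius map $F$ over $\mathbb{F}_q$, and we write $G=\bG^F$, $T=\bT^F$, etc. General references are \cite{CE3} and \cite{GM}. The first subsection applies to all primes $p$.

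\subsection{Series and subpairs}

Let $\bC$ be connected and reductive. A \emph{pair} in $\bC$ consists of an $F$-stable maximal torus $\bT$ and a character $\theta$ of $T$ of order prime to $p$. We regard $\theta$ also as a character of the cocharacter lattice $Y(\bT)$, as in \cite[\S5]{DL}. Two pairs are in the same \emph{series} if, so regarded, they are conjugate under $\bC$.

Let $\Phi$ and $W$ be the root system and Weyl group of $(\bC,\bT)$. Let $W_\theta$ be the stabilizer of $\theta$, and set $\Phi_\theta=\{\alpha\in\Phi\mid\theta(\alpha^\vee)=1\}$. If $Z(\bC)$ is connected, then $W_\theta=W(\Phi_\theta)$. Let $\bC_\theta$ be the reductive group with maximal torus $\bT$ and root system $\Phi_\theta$, with a Frobenius map extending $F|_{\bT}$. It need not be a subgroup of $\bC$. For $Q\le\bT$ and a set of roots $\Psi$, set $\Psi^Q=\{\alpha\in\Psi\mid\alpha(Q)=1\}$.

\begin{Defi}
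A pair $(\bT,\theta)$ is a \emph{label} for a subpair $(Q,e)$ of $C$ if $Q\le T$, and $e$ covers a block of $C^\circ_{\bC}(Q)^F$ that belongs to the series of $(\bT,\theta)$ in $C^\circ_{\bC}(Q)$, in the sense of \textup{(L1)} below.
\end{Defi}

Any two labels for $(Q,e)$ are conjugate under $C_{\bC}(Q)$. We need the following results.

\begin{enumerate}[{\rm(L1)}]
\item (Brou\'e--Michel \cite{BM}, Hiss; see \cite[Theorem 9.12]{CE3}.) Each block of $C$ contains a constituent of $R_{\bT}^{\bC}(\theta)$ for some pair, and the series of this pair is unique. We say that the block belongs to that series. For a $p$-element $x$, the map $\Br_x$ sends the sum of the blocks in a series to the sum of the blocks of $C^\circ_{\bC}(x)^F$ whose pairs lie in that series.

\item (Lusztig's Jordan decomposition; see \cite[\S2.6]{GM}.) If $W_\theta=W(\Phi_\theta)$, there is a bijection $\chi\mapsto\chi_u$ from the constituents of the Deligne--Lusztig characters in the series of $(\bT,\theta)$ to the unipotent characters of $C_\theta$. It preserves multiplicities in Deligne--Lusztig characters, up to sign.

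\item (Bonnaf\'e--Dat--Rouquier \cite[Theorem 1.1 and \S7]{BDR}.) Let $\bM\ge\bT$ be an $F$-stable Levi subgroup whose Weyl group contains $W_\theta$. Each block $b$ of $C$ in the series of $(\bT,\theta)$ corresponds to a block $b'$ of $M$ in the series of $(\bT,\theta)$, as follows. For each maximal $b'$-subpair $(D,e'_D)$, there is a maximal $b$-subpair $(D,e_D)$ defining the same fusion system. For each $Q\le D$, Lusztig induction from $C_M(Q)$ to $C_C(Q)$ sends the virtual characters of $e'_Q$ isomorphically to those of $e_Q$, and each label for $(Q,e'_Q)$ is one for $(Q,e_Q)$.
\end{enumerate}

The last sentence of (L3) describes the local equivalences induced by the splendid Rickard equivalence of \cite{BDR}. They are given by Deligne--Lusztig varieties of centralizers \cite[\S3]{BDR}; see also \cite{BP} for the correspondence of subpairs.

We call $\theta$ \emph{isolated} if $\Q\Phi_\theta=\Q\Phi$. Assume that this holds, that $\Phi$ is irreducible, and that $\Phi_\theta\ne\Phi$. Then $\Phi_\theta^\vee$ is obtained from the extended Dynkin diagram of $\Phi^\vee$ by deleting a node whose mark divides the order of $\theta$, and hence is prime to $p$. By inspection of the diagrams:
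\begin{equation}\label{e:isol}
\parbox{0.86\textwidth}{If $p$ is odd, then $\Phi_\theta$ has no component $A_{n-1}$ with $p\mid n$, except for $A_5A_1\subset E_6$ when $p=3$. If $p=2$, then $\Phi_\theta\subset\Phi$ is one of $A_2\subset G_2$, $A_2\tilde A_2\subset F_4$, $A_2^3\subset E_6$, $A_5A_2\subset E_7$, or $A_8,\,A_4^2,\,E_6A_2\subset E_8$.}
\end{equation}

\begin{Lem}\label{l:label}
Let $b$ be a block of $C$.
\begin{enuma}
\item If some $\chi\in\Irr(b)$ occurs in $R_{\bT}^{\bC}(\theta)$, then for each $p$-element $x\in T$, some $b$-subpair $(\gen{x},e)$ has label $(\bT,\theta)$.
\item Let $(R,e_R)\le(Q,e_Q)$ be $b$-subpairs, with $Q$ abelian and $Q/R$ cyclic. Assume that $(R,e_R)$ has a label $(\bT,\theta)$ such that $C_{W_\theta}(R)\le W(\Phi^R)$. Then the blocks of $C^\circ_{\bC}(R)^F$ covered by $e_R$ have stabilizer $C^\circ_{\bC}(R)^F$ in $C_C(R)$. Also, $(Q,e_Q)$ has a label, and each of its labels is one for $(R,e_R)$.
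\end{enuma}
\end{Lem}

\begin{proof}
\textbf{(a)} Let $d^x$ be the generalized decomposition map. It commutes with Lusztig restriction \cite[Theorem 21.4]{CE3}. The constituents of ${}^*R_{\bT}^{\bC}\chi$ have order prime to $p$, and $\theta$ is one of them. So $d^x\chi$ is not orthogonal to $R_{\bT}^{C^\circ_{\bC}(x)}(\theta)$. Now apply Brauer's second main theorem.

\step{(b)} Let $\epsilon$ be the sum of the blocks of $C^\circ_{\bC}(R)^F$ in the series of $(\bT,\theta)$. An element of $C_C(R)$ that fixes $\epsilon$ is congruent, modulo $C^\circ_{\bC}(R)$, to a representative of an element of $C_{W_\theta}(R)$. By hypothesis, it lies in $C^\circ_{\bC}(R)$. This proves the first claim.

Write $Q=R\gen{x}$. Since $\Br_x(e_R)e_Q\ne0$, there is a $C_C(R)$-conjugate $\epsilon'$ of $\epsilon$ fixed by $x$ such that $\Br_x(\epsilon')e_Q\ne0$. Thus $x\in C^\circ_{\bC}(R)$, and the rest follows from (L1) applied to $C^\circ_{\bC}(R)$.
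\end{proof}

\begin{Hyp}\label{h:G}
The group $[\bG,\bG]$ is simple and simply connected, and $Z(\bG)$ is connected. We call $\bG$ \emph{classical} if $G$ has type $A$, $B$, $C$, or $D$, possibly twisted, but not type ${}^3D_4$. In type $A$, we take $\bG=GL_N$. In the other classical types, $F^2$ acts on $Z(\bG)$ as the $q^2$-th power map. In type $E_6$, $\dim Z(\bG)\le1$. Finally, $b$ is a block of $G$ in the series of $(\bT,\theta)$, and $\calf=\calf(G,b)$.
\end{Hyp}

Each simply connected simple group is the derived subgroup of such a group $\bG$ \cite[\S1.7]{GM}. Centralizers of semisimple elements of $\bG$ are connected, so the hypothesis on $C_{W_\theta}(R)$ in Lemma \ref{l:label}(b) holds whenever $R$ is cyclic.

\subsection{Comparison with a principal block}

For unipotent blocks, a group like the group $\bH$ constructed below was used by Cabanes and Enguehard \cite{CE1}. See also \cite{E2}.

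\begin{Prop}\label{p:odd}
Assume Hypotheses \ref{h:G}, where $p$ is odd and $b$ has nonabelian defect groups. Assume either that $\bG$ is classical, or else that $\theta$ is isolated, $\Phi_\theta\ne\Phi$, and $p$ is good for $\Phi_\theta$. Then there is a connected reductive group $\bH$ over $\mathbb{F}_q$, of semisimple rank at most that of $\bG$, such that $\calf_p(H)$ is isomorphic to a subsystem of index prime to $p$ in $\calf$.
\end{Prop}

\begin{proof}
There is a decomposition
\begin{equation}\label{e:lattice}
Y(\bT)\otimes\Z_{(p)}=Y_0\oplus\textstyle\bigoplus_\Delta Y_\Delta,
\end{equation}
whose summands are permuted by $F$, with the following properties. The index $\Delta$ runs through the irreducible components of $\Phi_\theta$, and $W_\theta$ acts trivially on $Y_0$. Either $\Delta=A_{N-1}$ and $Y_\Delta$ is the lattice of $GL_N$, or $p$ is very good for $\Delta$ and $Y_\Delta$ is its coroot lattice. No power of $F$ acts on a component by triality. For classical groups, this is seen in the usual coordinates. Otherwise it follows from \eqref{e:isol}; for $A_5A_1\subset E_6$ and $p=3$, the factor $A_5$ combines with $Z(\bG)$ to give the lattice of $GL_6$. Exceptional components occur only for $E_7A_1$ and $E_6A_2$ in $E_8$, with $p\ge5$.

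In particular, $p$ is good for $\bG_\theta$ and is not a torsion prime for it. So for each $p$-subgroup $Q\le\bT$, the subsystem $\Phi_\theta^Q$ is parabolic in $\Phi_\theta$, and $C_{W_\theta}(Q)=W(\Phi_\theta^Q)$ \cite[\S2]{St}. By Lemma \ref{l:label}(b) and induction, each abelian $b$-subpair has a label, and labels are inherited by smaller subpairs.

We choose $\bT$ in Step 1 and construct $\bH$ in Step 2. In Steps 3 and 4, we check the hypotheses of Lemma \ref{l:compare}(c).

\step{Step 1:} Let $(E,e_E)$ be a $b$-subpair with $E$ elementary abelian of maximal rank, and set $\bC=C^\circ_{\bG}(E)$. Choose a label $(\bT,\theta)$ for it, and a constituent $\chi$ of $R_{\bT}^{\bC}(\theta)$ lying in a block covered by $e_E$. Set $\Psi=\Phi_\theta^E$, the root system of $\bC_\theta$.

Let $\bT_1$ be any $F$-stable maximal torus of $\bC_\theta$ such that $\chi_u$ occurs in $R_{\bT_1}(1)$. By (L2), Lemma \ref{l:label}(a), and the maximality of $E$, each element of order $p$ in $T_1$ lies in $E\le Z(\bC_\theta)$. Hence $C_\theta$ has no factor of type $A^\eps$ over a field of order congruent to $\eps$ modulo $p$. Indeed, each unipotent character of such a factor occurs for the diagonal torus, and that torus contains noncentral elements of order $p$. So $Z([\bC_\theta,\bC_\theta])^F$ is a $p'$-group, and therefore
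\begin{equation}\label{e:cusp}
p\nmid\bigl|T_1\cap[\bC_\theta,\bC_\theta]\bigr|\quad\text{for each such $\bT_1$.}
\end{equation}
Set $\bS=Z^\circ(\bC_\theta)\le\bT$ and $A=O_p(T)$. By \eqref{e:cusp}, $A\le\bS$. Also, $\Omega_1(A)=E$ and $\Phi_\theta^A=\Psi$.

\step{Step 2:} Let $\Phi'$ be the set of roots in $\Phi_\theta$ orthogonal to $\Psi$. Their coroots lie in $Y(\bS)$. Let $\bH$ be the reductive group with maximal torus $\bS$ and root system $\Phi'$, with a Frobenius map extending $F|_{\bS}$. Set
\[ W'=W(\Phi')^F\ \nsg\ \widehat W=\bigl(N_{W_\theta}(\Psi)/W(\Psi)\bigr)^F. \]
Both groups act faithfully on $E$. By \eqref{e:lattice}, the groups $A$, $W'$, and $\widehat W$ are products indexed by the $F$-orbits of components, with an extra factor of $A$ coming from $Y_0$.

Fix a component $\Delta$ whose orbit has length $d$. Set $q_1=q^d$, and let $e$ be the order of $q_1$ modulo $p$. Then $F^d$ acts on $Y_\Delta$ as $q_1\phi$, where $\phi$ has finite order. The $p$-part of $\phi$ lies in $W(\Delta)$ and centralizes $E$, so it lies in $W(\Psi)$. Hence $\Psi\cap\Delta$ defines an $e$-split Levi subgroup. By \eqref{e:cusp}, the corresponding factor of $\chi_u$ is $e$-cuspidal \cite[\S2]{BMM}. The list of unipotent $e$-cuspidal pairs \cite[\S3 and Tables]{BMM} leaves three possibilities.
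\begin{enumerate}[{\rm(i)}]
\item $\Delta$ is classical, and the Levi subgroup is a product of $n$ isomorphic tori and one group of the same classical type as $\Delta$. We have $A_\Delta\cong(\Z/p^a)^n$, and each of $W'_\Delta$ and $\widehat W_\Delta$ is $G(m,1,n)$ or $G(m,2,n)$. In type $A^\eps$, $m>1$ is the order of $\eps q_1$ modulo $p$. In the other types, $m$ is twice the order of $q_1^2$.
\item $\Delta$ has type $A$, $E_6$, or $E_7$, $\Psi\cap\Delta=\varnothing$, $F^d$ acts on $Y_\Delta$ as a scalar $\eps q_1\equiv1\pmod p$, and $W'_\Delta=\widehat W_\Delta=W(\Delta)$.
\item $\Delta$ has type $E_6$ or $E_7$, and $\widehat W_\Delta$ is a $p'$-group.
\end{enumerate}
In particular, $p\nmid|\widehat W:W'|$. Choose $P\in\Syl_p(W')$, consisting of permutation matrices in case (i). Set $Z=C_E(P)$ and $\Xi=(\Phi')^Z$. We claim that
\begin{equation}\label{e:Xi}
\parbox{0.86\textwidth}{$\Phi_\theta^Z=\Psi\sqcup\Xi$, $P\le W(\Xi)$, the components of $\Xi$ have types $A_{p^i-1}$, and $Y(\bS)\otimes\Z_{(p)}$ is the sum of the corresponding lattices of $GL_{p^i}$ and a lattice fixed by $W(\Xi)$, compatibly with $F$.}
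\end{equation}
There is nothing to check for a factor where $P$ is trivial. In classical types, $Z$ consists of the vectors that are constant on the orbits of $P$. Each orbit of length $p^i$ gives a factor $GL_{p^i}^\eta(q_2)$ of the centralizer, where $q_2\equiv\eta\pmod p$, and $\bS$ is diagonal in it.

In types $E_6$ and $E_7$, a nontrivial factor of $P$ is generated by a Coxeter element of a parabolic subsystem $A_{p-1}$. This lies in a subsystem $A_p$, whose lattice is unimodular at $p$ and so splits off as the lattice of $GL_p$. A root that vanishes on $Z$ has all of its coefficients outside $A_{p-1}$ divisible by $p$. Since $p$ is good, it lies in $A_{p-1}$. This proves \eqref{e:Xi}.

Set $\bK=C_{\bH}(Z)$. It is connected, since $C_{W(\Phi')}(Z)=W(\Xi)$. By \eqref{e:Xi}, it is related by central isogenies of degree prime to $p$ to a product of a torus and groups $GL_{p^i}$. These isogenies do not change the fusion system, since the outer diagonal automorphisms form a $p$-group. Fix $D_0\in\Syl_p(K)$ with $A\le D_0$ and $D_0/A=P$. Then $(\calf_{D_0}(K),A)$ is linear, and $Z=\Omega_1(Z(D_0))$. Also, $C_H(A)=\bS^F$ and $\Aut_H(A)=W'$. Since $A$ is characteristic in $D_0$, it follows that $D_0\in\Syl_p(H)$.

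\step{Step 3:} The subpair $(Z,e_Z)\le(E,e_E)$ has label $(\bT,\theta)$. Let $\bM$ be the Levi subgroup of $C^\circ_{\bG}(Z)$ with root system $\Phi^Z\cap\Q(\Psi\sqcup\Xi)$. By Lemma \ref{l:label}(b), (B3), and (L3), the block $e_Z$ has the same fusion system as a block $b'$ of $M$ in the series of $(\bT,\theta)$.

The character $\theta$ is isolated in $\bM$. So by \eqref{e:isol}, the components of $\Xi$ are components of the root system of $\bM$. The subgroup of $\bM$ generated by $\bS$ and the root groups for $\Xi$ has the same root datum and $F$-action as $\bK$, and we identify it with $\bK$. Then $\bM=\bK\bL_0$ is a central product, where $\bL_0$ is semisimple with root system $\Phi\cap\Q\Psi$. By \eqref{e:cusp}, $T\cap\bL_0$ is a $p'$-group, so $|K\cap L_0|=|M:KL_0|$ is prime to $p$. Since the outer diagonal automorphisms of $K$ form a $p$-group, $M$ is the central product of $K$ and $(Z(\bK)\bL_0)^F$.

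The character $\theta|_{\bS^F}$ extends to a linear $p'$-character of $K$, and the principal block is the only unipotent block of $K$ \cite{CE2}. So $b'$ covers the twist of the principal block of $K$ by this character. Thus $b'$ has a defect group $D_0\times D_1$ with $D_1\le L_0$. By the maximality of the rank of $E\le D_0$, we have $D_1=1$. Hence $\calf(M,b')=\calf_{D_0}(K)$ by (B2).

The Weyl group of $\bM$ is the product of $W(\Xi)\le W_\theta$ and the Weyl group of $C_{\bM}(A)=\bS\bL_0$. So the $b'$-subpair at $A$ has label $(\bT,\theta)$. By (L3), we obtain a maximal $e_Z$-subpair $(D_0,e_{D_0})$ with fusion system $\calf_{D_0}(K)$, such that $(A,e_A)\le(D_0,e_{D_0})$ has label $(\bT,\theta)$.

\step{Step 4:} Choose a maximal $b$-subpair $(D,e_D)\ge(D_0,e_{D_0})$, and use it to define $\calf$. Thus $C_D(Z)=D_0$. Each $g\in N_G(A,e_A)$ permutes the labels for $(A,e_A)$, and so acts on $A$ like some $w\in W_\theta$. Then $w$ normalizes $\Psi$, and $w^{-1}F(w)\in C_{W_\theta}(A)=W(\Psi)$. Hence
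\[ \Aut_\calf(A)\le\widehat W. \]
Since $C_D(A)=A$ and $D_0/A\in\Syl_p(\widehat W)$, we get $N_D(D_0)\le N_D(A)=D_0$. So $D=D_0$.

Since $D$ is nonabelian, $P\ne1$. So an exceptional component of $\Phi_\theta$, if there is one, is as in case (ii), and all components of $\Psi$ are classical. Let $w\in W'$, and choose a representative in $N_G(\bT)$. Since $w$ fixes $\theta$ and centralizes $W(\Psi)$, this representative fixes each Deligne--Lusztig character of $C^\circ_{\bG}(A)^F$ in the series of $(\bT,\theta)$. Unipotent characters of classical groups are determined by their multiplicities in Deligne--Lusztig characters \cite[\S6]{DM}. By (L2), the representative therefore fixes all constituents in this series, and so fixes $e_A$.

Thus $W'\nsg\Aut_\calf(A)$, and Lemma \ref{l:compare}(c) applies to $\calf$ and $\calf_D(H)$.
\end{proof}

\section{Exceptional groups at bad primes}\label{s:bad}

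We next handle the isolated blocks not covered by Proposition \ref{p:odd}. The following is part of the classification of unipotent blocks and their defect groups. It is due to Cabanes and Enguehard for good primes, and to Enguehard for bad primes.

\begin{Thm}[{\cite{CE2}, \cite[Th\'eor\`eme A and \S3]{E1}}]\label{t:unip}
Let $\bG$ be connected and reductive, with $[\bG,\bG]$ simple of exceptional type or of type ${}^3D_4$. Let $b$ be a nonprincipal unipotent block of $G$ with nonabelian defect groups. Then one of the following holds.
\begin{enuma}
\item $p=2$, $\bG$ has type $E_7$ or $E_8$, and the defect groups have sectional rank at most $4$ modulo $Z(G)$.
\item $p=3$, and $G$ has type $E_6^\eps$, $E_7$, or $E_8$, where $q\equiv\eps\pmod3$. There is a Levi subgroup $\bL$ of type $D_4$ containing a maximal torus on whose semisimple part $F$ acts as $\eps q$. For $A=O_3(Z(\bL)^F)$, there is a centric $b$-subpair $(A,e_A)$ with automizer $N_G(\bL)/L$. This group is $W(A_2)$, $W(C_3)$, or $W(F_4)$, respectively.
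\end{enuma}
Also, the nonprincipal unipotent $2$-blocks of $E_6^\pm(q)$ have defect zero.
\end{Thm}

In each group in (b), there is one such block, which we call the \emph{$D_4$-block}. By Lemma \ref{l:normal}(d) and (B2), its simple components depend only on the root system and on $q$. So we are free to choose a convenient form of $\bG$.

\begin{Prop}\label{p:D4}
Let $p=3$. Let $\bG_8$ and $\bG_7$ be simply connected of types $E_8$ and $E_7$, and let $\bG_6\le\bG_7$ be a Levi subgroup of type $E_6^\eps$. The $D_4$-blocks of $G_6$, $G_7$, and $G_8$ have the fusion systems of $GL_3^\eps(q)$, $Sp_6(q)$, and $F_4(q)$, respectively.
\end{Prop}

\begin{proof}
In each case, let $\calf$ be the fusion system of the block, over a defect group $D$ in which $A$ is fully normalized. Set $W=\Aut_\calf(A)$, and let $3^a$ be the $3$-part of $q-\eps$.

\step{Step 1: $G_6$.} Here $A$ is the permutation module $(\Z/3^a)^3$ for $W\cong\Sigma_3$. So $N_\calf(A)$ has model $A\rtimes\Sigma_3$, and $N_D(A)\cong\Z/3^a\wr C_3$. Since $A$ is characteristic in this group, $D=N_D(A)$. The subgroup $Z=Z(D)=O_3(Z(G_6))$ is central in $\calf$.

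Let $Q\ne A$ be $\calf$-essential. The subgroup $Q\cap A$ is not $\Aut_\calf(Q)$-invariant, since otherwise $N_A(Q)$ would give a nontrivial subgroup of $O_3(\Out_\calf(Q))$. So $Q$ has two abelian subgroups of index $3$ containing $Z$. Their intersection is central in $Q$, and hence equals $Z$. Thus $Q$ is nonabelian and $Q/Z\cong C_3^2$. The group of all automorphisms of $Q$ trivial on $Z$ induces a subgroup of $SL_2(3)$ on $Q/Z$, with kernel $\mathrm{Inn}(Q)$. Since $Q$ is essential, $\Aut_\calf(Q)$ is this whole group, and it induces $SL_2(3)$.

The cubing map $Q/Z\to Z/Z^3$ is an invariant homomorphism, and so is trivial. Hence $Q=Z_2(D)\gen{x}$ for some $x\notin A$ of order $3$. All such subgroups are conjugate in $D$. By Alperin's fusion theorem, there is thus at most one possibility for $\calf$ other than $N_\calf(A)$, and $\calf_3(GL_3^\eps(q))$ is one.

Assume that $\calf=N_\calf(A)$, and fix $x\in D\smallsetminus A$ of order $3$. Then $e_{\gen{x}}$ has defect group $Z\times\gen{x}$, of rank $2$. It is a nonprincipal unipotent block by (L1) and Brauer's third main theorem. Now $C_{\bG_6}(x)$ is connected, so $x$ is $G_6$-conjugate into a maximal torus on which $F$ acts as $\eps q$. The components of $C_{G_6}(x)$ thus have types $A^\eps$, $D_4$, or $D_5^\eps$. By \cite{CE2}, a nonprincipal unipotent $3$-block of such a group comes from a Levi subgroup of type $D_4$, and its defect groups have rank at least $7-4=3$. This is a contradiction.

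So $\calf\cong\calf_3(GL_3^\eps(q))$. More precisely, each isomorphism from $A$ to the diagonal $3$-subgroup that sends $W$ to $\Sigma_3$ extends to an isomorphism of fusion systems.

\step{Step 2: $G_7$.} The groups $A$ and $D$ are as before, and $W=G(2,1,3)$. The centralizer of $\Omega_1(Z(D))$ is $G_6$, with its $D_4$-block. In $Sp_6(q)$, the corresponding centralizer is $GL_3^\eps(q)$, and the automizer of $A$ is the same. Apply Step 1 and Lemma \ref{l:compare}(c).

\step{Step 3: a centralizer in $G_8$.} Set $\bS=Z(\bL)$. Then $Y(\bS)$ is the $D_4$ lattice, and $W$ is its full isometry group. So we can identify $(\bS,W)$ with a maximal torus and the Weyl group of a group $\bH$ of type $F_4$, compatibly with $F$.

Let $\bC=\bC_1\bC_2\ge\bL$ be a subgroup of type $E_6A_2$, and let $z\in A$ generate its center. Then $\bC=C_{\bG_8}(z)$ and $C_W(z)\cong\Sigma_3\times\Sigma_3$. So $\bK=C_{\bH}(z)$ is a central product $\bK_1\bK_2$ of two copies of $SL_3$, numbered so that $\bS\cap\bK_i=(\bS\cap\bC_i)^\circ$.

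Let $\bU$ be a one-dimensional torus on which $F$ acts as $\eps q$. For a group $\bX$ with $z\in Z(\bX)$, let $\bX^+$ be the central product of $\bX$ and $\bU$ over $\gen{z}$. Then $\bC_1^+\cong\bG_6$, while $\bC_2^+$, $\bK_1^+$, and $\bK_2^+$ are isomorphic to $GL_3$. By Step 1, the product of the $D_4$-block of $C_1^+$ and the principal block of $C_2^+$ has the fusion system of $K_1^+\times K_2^+$. The isomorphism can be chosen to be the identity on the Sylow $3$-subgroup of the common torus.

Dividing by the antidiagonal copy of $\bU$ gives the same statement for $C^+$ and $K^+$. The subgroups $C\nsg C^+$ and $K\nsg K^+$ have $3$-power index, apart from a central direct factor of order prime to $3$. By Lemma \ref{l:normal}(a), they determine subsystems of $3$-power index. In each case the underlying group is generated by $A$ and the focal subgroup, so these subsystems correspond \cite[Theorem I.7.4]{AKO}. Thus the block $e_{\gen{z}}$ of $C$ has fusion system $\calf_3(K)$, by an isomorphism that is the identity on $A$.

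The group $K$ contains a Sylow $3$-subgroup of $H=F_4(q)$, and in it, $\Omega_1(A)$ is the only elementary abelian subgroup of rank $4$ \cite[10-2]{GL}. So $A$ is characteristic in $N_D(A)$, we have $D=N_D(A)$, and $A$ is weakly closed. We identify $D$ with a Sylow $3$-subgroup of $H$, so that $C_\calf(z)=\calf_D(K)$.

\step{Step 4: $G_8$.} Let $\delta\in Z^1(C_W(z);A)$, and let $\alpha_1,\dots,\alpha_4$ be simple roots for $\bK$, with reflections $s_i$. Then $\delta(s_i)=\alpha_i^\vee(u_i)$ for some $3^a$-th roots of unity $u_i$. Choose $t\in\bS$ with $\alpha_i(t)=u_i$ for each $i$. Then $t^{-1}F(t)\in Z(\bK)$, so $t$ normalizes $K$, and it induces $\alpha_\delta$ on $D$. By Lemma \ref{l:compare}(b), we can thus assume that $N_\calf(A)=N_{\calf_D(H)}(A)$.

We claim that $\calf_D(H)\le\calf$. Let $Q$ be $D$ or an essential subgroup for $\calf_D(H)$, fix $\varphi\in\Aut_H(Q)$, and set $y=\varphi(z)\in Z(Q)$. By Lemma \ref{l:compare}(a), it suffices to show that $y$ is $K$-conjugate into $A$.

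Assume otherwise. Since $y$ is $\bK$-conjugate into $A$, its centralizer in $\bK$ must be disconnected. So both components of $y$ have three distinct eigenvalues, and $C_K(y)$ is an extension of a torus of order $(q^2+\eps q+1)^2$ by $C_3$. Its Sylow $3$-subgroups are nontoral and elementary abelian of order $27$, and $Q$ is one of them since it is centric. For such subgroups, $C_{\bH}(Q)=Q$ and $N_{\bH}(Q)/Q\cong SL_3(3)$ \cite{Gri,CLSS}. Since $n^{-1}F(n)\in Q$ for each $n\in N_{\bH}(Q)$, the group $\Aut_H(Q)$ has index at most $27$ in $SL_3(3)$. So it is $SL_3(3)$ or has a nontrivial normal $3$-subgroup. In neither case is $Q$ essential. This proves the claim.

Each element of order $3$ in $H$ is $H$-conjugate into $A$, and $W$ controls fusion in $A$ in both systems. So $\calf=\calf_D(H)$ by Lemma \ref{l:control}.
\end{proof}

\begin{Lem}\label{l:E7A1}
Assume Hypotheses \ref{h:G}, with $p=3$, $\bG=E_8$, and $\Phi_\theta=E_7A_1$. Then $\calf$ has a normal subgroup of order $3$ whose centralizer in $\bG$ is a Levi subgroup of type $E_7$.
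\end{Lem}

\begin{proof}
Call a subgroup $Z\le D$ of order $3$ \emph{special} if $\Phi_\theta^Z$ has type $E_7$ for the labels $(\bT,\theta)$ of $(Z,e_Z)$. This property is invariant under $\calf$-conjugacy. Both unipotent characters in type $A_1$ occur for both classes of tori. So by (L2) and Lemma \ref{l:label}(a), there is a special subgroup $Z$.

Assume that $Z'$ is special and commutes with $Z$. By Lemma \ref{l:label}(b), the subpair at $ZZ'$ has a label $(\bT,\theta)$, which is also a label at $Z$ and at $Z'$. Both subgroups lie in the one-dimensional torus annihilated by the component $E_7$ of $\Phi_\theta$, so $Z'=Z$. It follows that $N_D(C_D(Z))\le N_D(Z)=C_D(Z)$, and hence that $C_D(Z)=D$. So $Z$ is the only special subgroup. It is strongly closed and abelian, and thus normal in $\calf$.
\end{proof}

\begin{Prop}\label{p:two}
Assume Hypotheses \ref{h:G}, where $p=2$, $\Phi$ has type $F_4$ or $E_n$, $\theta$ is isolated, and $\Phi_\theta\ne\Phi$. Then either $\calf\cong\calf_2(G_\theta)$, or the defect groups of $b$ have sectional rank at most $3$.
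\end{Prop}

\begin{proof}
By \eqref{e:isol}, $\Phi_\theta$ is closed in $\Phi$. So $\bH=\bG_\theta$ can be taken to be an $F$-stable subgroup of $\bG$, and $\theta$ extends to a linear character of $H$ of odd order. The fundamental group of $[\bH,\bH]$ has odd order, so centralizers of involutions in $\bH$ are connected.

Let $z\in H$ be the involution defined as follows. Its component in each factor $SL_n$ is $\diag(-I_j,I_{n-j})$, where $j$ is the largest power of $2$ less than $n$. Its component in a factor $E_6$ is trivial. Set $\bM=C_{\bH}(z)$. Then $|H:M|$ is odd. The components of $\bM$ have types $A_1$, $A_3$, $A_7$, or $E_6$, whereas each subsystem listed for $p=2$ in \eqref{e:isol} has a component $A_2$, $A_4$, or $A_8$. So $\bM$ is a Levi subgroup of $C_{\bG}(z)$.

Each unipotent character in type $A^\pm$ occurs for the diagonal torus. So by (L2) and Lemma \ref{l:label}(a), there is a $b$-subpair $(\gen{z},e)$ with a label $(\bT,\theta)$ such that $\bT\le\bM$. By (L3), $e$ corresponds to the twist by $\theta$ of a unipotent block $u$ of $M$.

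Assume first that $u$ is not principal. Groups of classical type have only one unipotent $2$-block \cite[Theorem 21.14]{CE3}, so $\Phi_\theta=E_6A_2$. By the last statement in Theorem \ref{t:unip}, a defect group $D_0$ of $e$ is isomorphic to a Sylow $2$-subgroup of $GL_2^\pm(q)$. Since $z$ is its only central involution, $D_0$ is also a defect group of $b$. It has sectional rank at most $3$.

Now assume that $u$ is principal, and fix $D\in\Syl_2(M)$. All characters of $b$ have degree divisible by $|G:H|_2$, so $D$ is a defect group of $b$. By (L3), we can choose $(D,e_D)$ so that $C_\calf(z)=\calf_D(M)$.

Let $Q\le D$ be $2$-centric in $H$. Then $z\in Q$, and $\bT_Q=C^\circ_{\bH}(Q)$ is a torus since $C_H(Q)$ has a central Sylow $2$-subgroup. Also, $C_H(Q)/T_Q$ is a $2$-group, as is the component group of the centralizer of any finite $2$-group in a connected reductive group. So $\Ind_{T_Q}^{C_H(Q)}\theta$ lies in the twist of the principal block by $\theta$. By (L3), $e_Q$ is the block that contains the nonzero virtual character
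\[ \Ind_{C^\circ_{\bG}(Q)^F}^{C_G(Q)}\,R_{\bT_Q}^{C^\circ_{\bG}(Q)}(\theta|_{T_Q}). \]
This does not depend on a choice of Borel subgroup, and so is fixed by $N_H(Q)$. By Alperin's fusion theorem, $\calf_D(H)\le\calf$.

Fix $y\in z^\calf$, and an $F$-stable maximal torus $\bT'\le\bM$ containing $y$. By (L3) and Lemma \ref{l:label}(b), $(\bT',\theta)$ is a label at $\gen{y,z}$, and hence at $\gen{y}$ and at $\gen{z}$. So some element of $N_{\bG}(\bT')$ fixes $\theta$ and sends $z$ to $y$. This element lies in $\bH$, since $W_\theta=W(\Phi_\theta)$. Since $C_{\bH}(z)$ is connected, $y$ is $H$-conjugate to $z$. So $\calf=\calf_D(H)$ by Lemma \ref{l:control}.
\end{proof}

We can now summarize what has been shown about reductive groups.

\begin{Thm}\label{t:Lie}
Let $\bG$ be connected and reductive, and let $b$ be a block of $G$. If $p\le3$, or if $\bG$ has semisimple rank at most $8$, then all simple components of $\calf(G,b)$ are realizable.
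\end{Thm}

\begin{proof}
By Lemma \ref{l:normal}(d) and (B2), the simple components are those of blocks of the simply connected simple factors of $\bG$. So the result holds for principal blocks by Theorem \ref{t:known}(c), and in general we can assume Hypotheses \ref{h:G}. We can also assume that the defect groups are nonabelian. By (L3) and induction on the semisimple rank, we can assume that $\theta$ is isolated. If $p=2$, types $G_2$ and ${}^3D_4$ are covered by Theorem \ref{t:known}(d), since these simple groups have sectional $2$-rank $4$.

If $\Phi_\theta=\Phi$, then after twisting by a linear character, $b$ is unipotent. If $\bG$ is classical, then either $p=2$ and $b$ is principal, or Proposition \ref{p:odd} applies. Otherwise, apply Theorem \ref{t:unip}, Proposition \ref{p:D4}, and Theorem \ref{t:known}(d).

Assume that $\Phi_\theta\ne\Phi$. If $p=2$, apply \eqref{e:isol}, Proposition \ref{p:two}, and Theorem \ref{t:known}(d). If $p$ is odd and good for $\Phi_\theta$, apply Proposition \ref{p:odd}. The only case left is that of Lemma \ref{l:E7A1}. There, the components of $\calf$ are those of $C_\calf(Z)$ for the normal subgroup $Z$ of that lemma, and the result follows from (B1) and induction.
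\end{proof}

\section{Realizability of block fusion systems}\label{s:main}

What remains is to study extensions of classical groups whose blocks have an exotic component.

\begin{proof}[Proof of Theorem \ref{ThB}]
Let $(G,b)$ be a minimal counterexample, and let $\calf$, $\calc$, $L$, and $c$ be as in Proposition \ref{p:minimal}. By Proposition \ref{p:other} and Theorem \ref{t:Lie}, $p\ge5$ and $L=[\bG,\bG]^F/Z_0$, where $Z_0$ is central and $\bG$ is a classical group of semisimple rank at least $9$ as in Hypotheses \ref{h:G}. (Here $G$ no longer stands for $\bG^F$.) Set $\widetilde L=\bG^F/Z_0$, and let $\tilde c$ be a block of $\widetilde L$ covering $c$.

In Step 1, we describe $\calc$. In Step 2, we show that $\calf$ is realizable if it contains a certain reflection. This reflection is found in Step 3.

\step{Step 1:} Apply Proposition \ref{p:odd} to the block of $\bG^F$ that dominates $\tilde c$, and keep the notation of its proof. Then $\calc$ is a simple component of $\calf_p(H)$. Since $\calc$ is exotic, Theorem \ref{t:known}(c) implies that $q\not\equiv\pm1\pmod p$. So $|Z_0|$ and $|\widetilde L:L|$ are prime to $p$, and $\Out(L)$ is $p$-nilpotent.

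Thus there is $G_0\nsg G$ of $p$-power index, containing $Z(G)L$, such that $p\nmid|G_0:L|$. If $G_0<G$, then the block of $G_0$ covered by $b$ has a realizable fusion system. So $\calf$ is realizable by Lemma \ref{l:normal}(a) and Theorem \ref{t:known}(a), which is false. Hence $p\nmid|G:L|$.

By Lemma \ref{l:normal}(b), we can choose maximal subpairs $(D,e_D)$, $(D,f_D)$, and $(D,\tilde e_D)$ for $b$, $c$, and $\tilde c$, so that $e_Q$ and $\tilde e_Q$ both cover $f_Q$ for each $Q\le D$, and
\[ O^{p'}(\calf)=O^{p'}(\calf(\widetilde L,\tilde c))=O^{p'}(\calf_D(H)). \]
The last system is a direct product according to \eqref{e:lattice}. It has one component and no nontrivial normal $p$-subgroup. So only one factor is nontrivial, and it comes from the orbit of a component $\Delta$ of $\Phi_\theta$. By Theorem \ref{t:known}(c), $O^{p'}(\calf)=\calc$, and $\Delta$ is as in case (i), with $m\ge3$ and $n\ge p$. Thus $A\cong(\Z/p^a)^n$. By \cite{Ru} and \cite[\S4]{OR},
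\[ W_0:=\Aut_\calc(A)=G(m,m,n). \]

Set $W_1=\Aut_\calf(A)$. It contains $W_0$ as a normal subgroup of index prime to $p$. It normalizes the diagonal subgroup $O_{p'}(W_0)$, and so consists of monomial matrices. Let $X<A$ be the product of the last $n-1$ factors. Then $C_{W_1}(X)$ consists of the matrices $\diag(u,1,\dots,1)$ with $u^{m_1}=1$, for some $m_1\mid(p-1)$. Set $r=\gcd(m,2)$.

\step{Step 2:} We show that $\calf$ is realizable if $m/r$ divides $m_1$.

Set $W^*=G(m,r,n)$. We first find a realizable subsystem $\calf^*$ of index prime to $p$ in $\calf_D(H)$ such that $\Aut_{\calf^*}(A)=W^*$. If $W'=W^*$, take $\calf_D(H)$ itself. Otherwise, $m$ is even. Let $\eta$ be the sign such that $q_1^{m/2}\equiv\eta\pmod p$, and let $H^*$ be the group $SO_{mn}^\pm(q_1)$ that contains $GL_n^\eta(q_1^{m/2})$. In $H^*$, the automizer of $A$ is $W^*$, and the centralizer of $Z=\Omega_1(Z(D))$ is a product of groups $GL_{p^i}^\eta(q_1^{m/2})$.

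The fusion system of $C_H(Z)$ is that of the same product or, in type $A$, that of the corresponding product of groups $GL_{p^i}(q_1^m)$. The inclusion $GL_j^\eta(q_1^{m/2})\le GL_j(q_1^m)$ has index prime to $p$, and preserves fusion by the Lang--Steinberg theorem, since centralizers in $GL_j$ are connected. So by Lemma \ref{l:compare}(c), we can take $\calf^*=\calf_D(H^*)$.

If $m/r$ divides $m_1$, then $W_0\le W^*\nsg W_1$. Restriction to $A$ induces a homomorphism
\[ \rho\colon\Out(\calc)\longrightarrow N_{\Aut(A)}(W_0)/W_0. \]
By the extension axiom, each class in its kernel is represented by an automorphism that is the identity on $A=C_D(A)$. So the kernel is a $p$-group. By the Frattini argument, $\rho$ sends the $p'$-group $\Aut_\calf(D)/\Aut_\calc(D)$ isomorphically to $W_1/W_0$. So by \cite[Theorem I.7.7]{AKO}, there is $\calf_1\nsg\calf$ of index prime to $p$ with $\Aut_{\calf_1}(A)=W^*$.

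The $p'$-subgroups of $\Out(\calc)$ determined by $\calf_1$ and $\calf^*$ have the same image under $\rho$. They are conjugate by the Schur--Zassenhaus theorem, and hence $\calf_1\cong\calf^*$. So $\calf$ is realizable by Theorem \ref{t:known}(a).

\step{Step 3:} We show that $m/r$ divides $m_1$.

We have $C_D(X')=A$ for each image $X'$ of $X$ under a monomial matrix. Since $A$ is weakly closed, $X$ is fully centralized in each of the three block fusion systems. By (B1) and (B2), the images of $e_X$, $f_X$, and $\tilde e_X$ modulo $X$ are thus blocks with cyclic defect group $A/X$. The first has inertial index $m_1$. The last has inertial index $m_2$ dividing $m$, since $\widehat W\le G(m,1,n)$. Let $\Gamma$ be the group of automorphisms of $L$ generated by the stabilizers of $f_X$ in $C_G(X)$ and $C_{\widetilde L}(X)$. By Lemma \ref{l:cyclic},
\begin{equation}\label{e:orbits}
\text{$\Gamma$ has at most $\gcd(m_1,m)$ orbits on $\IBr(f_X)$.}
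\end{equation}
It now suffices to find at least $m/2$ orbits, since a divisor of $m$ that is at least $m/2$ is a multiple of $m/r$.

We inflate all blocks and characters along the quotient by the $p'$-group $Z_0$. The groups $\bX=C_{\bG}(X)$ and $\bL=C_{\bG}(A)$ are Levi subgroups of $\bG$. Let $\lambda$ be the canonical character of $\tilde e_A$. Since $\lambda$ has central defect, the factor of $\lambda_u$ belonging to $\Delta$ is labelled by a core. In type $A$, this is a partition with no hooks of length $h=m$. In the other types, it is a symbol with no hooks, or with no cohooks, of length $h=m/2$.

For classical groups with connected center, the Jordan decomposition commutes with Lusztig induction up to sign \cite[\S4.7]{GM}. So the constituents $\chi$ of $R_{\bL}^{\bX}\lambda$ correspond to all ways of adding one hook, or cohook, of length $h$ to this core \cite[\S4.6]{GM}. Each such $\chi$ lies in $\tilde e_X$. To see this, write $A=X\gen{x}$. Then $d^x\chi$ is the restriction of ${}^*R_{\bL}^{\bX}\chi$ to the $p$-regular elements. Since $\lambda$ is the only constituent of ${}^*R_{\bL}^{\bX}\chi$ in the block $\tilde e_A$, the component of $d^x\chi$ in that block is nonzero, and Brauer's second main theorem applies.

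Let $a(\chi)$ be the order of vanishing at zero of the degree polynomial of $\chi$ \cite[\S2.3]{GM}. It is equal to $a(\chi_u)$. Represent the core by a $\beta$-set or symbol with sufficiently many entries. Up to a constant, $a(\chi_u)$ is the sum of $\min(y,y')$ over all unordered pairs of entries in the label of $\chi_u$ \cite[\S\S4.3--4.4]{GM}. Adding a hook or cohook replaces an entry $y$ by $y+h$, and this can be done for some $y$ in each residue class modulo $h$. It increases the sum by
\[ \textstyle\sum_{j=1}^h\nu(y+j), \]
where $\nu(i)$ is the number of entries of the core that are at least $i$. This expression is strictly decreasing as $y$ runs through the distinct entries. So the numbers $a(\chi)$ take at least $h\ge m/2$ values.

Set $\bX_0=\bX\cap[\bG,\bG]$. Let $\mathcal{B}\subseteq\Irr(f_X)$ be the set of characters that lie in Lusztig series of $\bX_0^F$ indexed by $p'$-elements. The restriction to $\bX_0^F$ of each of the above characters $\chi$ has a constituent in $\mathcal{B}$. Its degree polynomial is a constant multiple of that of $\chi$.

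Each element of $\Gamma$ is induced by a bijective endomorphism of $[\bG,\bG]$ that commutes with $F$ and centralizes $X$. This endomorphism permutes the Deligne--Lusztig characters of $\bX_0^F$, and preserves the order polynomials of tori. So it preserves $\mathcal{B}$, and preserves degree polynomials. Hence $\Gamma$ has at least $m/2$ orbits on $\mathcal{B}$.

Finally, $p$ is good for $\bX_0$ and does not divide $|(Z(\bX_0)/Z^\circ(\bX_0))^F|$. By \cite{Ge}, $\mathcal{B}$ is a basic set for $f_X$. So $\Gamma$ has the same number of orbits on $\IBr(f_X)$ as on $\mathcal{B}$. By \eqref{e:orbits}, $m/r$ divides $m_1$. Then $\calf$ is realizable by Step 2, and this contradiction finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThA} and Corollary \ref{CrC}]
In the situation of Theorem \ref{ThA}, the subsystem $\cale$ is realizable by Theorem \ref{ThB}, and so $\calf$ is tamely realized by Theorem \ref{t:known}(a). In the situation of Corollary \ref{CrC}, each component is realizable by Theorem \ref{ThB}, and \cite[Corollary B]{BMOR} applies.
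\end{proof}

\begin{thebibliography}{BCGLO}

\bibitem[AOV1]{AOV1} K. Andersen, B. Oliver, and J. Ventura, Reduced, tame and exotic fusion systems, Proc. London Math. Soc. 105 (2012).

\bibitem[AOV2]{AOV2} K. Andersen, B. Oliver, and J. Ventura, Reduced fusion systems over $2$-groups of small order, J. Algebra 489 (2017).

\bibitem[A]{A} M. Aschbacher, The generalized Fitting subsystem of a fusion system, Mem. Amer. Math. Soc. 209 (2011).

\bibitem[AKO]{AKO} M. Aschbacher, R. Kessar, and B. Oliver, Fusion systems in algebra and topology, Cambridge Univ. Press (2011).

\bibitem[BP]{BP} R. Boltje and P. Perepelitsky, $p$-permutation equivalences between blocks of group algebras, arXiv:2007.09253.

\bibitem[BDR]{BDR} C. Bonnaf\'e, J.-F. Dat, and R. Rouquier, Derived categories and Deligne--Lusztig varieties II, Ann. of Math. 185 (2017).

\bibitem[BCGLO]{BCGLO} C. Broto, N. Castellana, J. Grodal, R. Levi, and B. Oliver, Extensions of $p$-local finite groups, Trans. Amer. Math. Soc. 359 (2007).

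\bibitem[BMOR]{BMOR} C. Broto, J. M\o{}ller, B. Oliver, and A. Ruiz, Realizability and tameness of fusion systems, Proc. London Math. Soc. 127 (2023); arXiv:2102.08278.

\bibitem[Br]{Br} M. Brou\'e, Les $\ell$-blocs des groupes $GL(n,q)$ et $U(n,q^2)$ et leurs structures locales, Ast\'erisque 133--134 (1986).

\bibitem[BMM]{BMM} M. Brou\'e, G. Malle, and J. Michel, Generic blocks of finite reductive groups, Ast\'erisque 212 (1993).

\bibitem[BM]{BM} M. Brou\'e and J. Michel, Blocs et s\'eries de Lusztig dans un groupe r\'eductif fini, J. Reine Angew. Math. 395 (1989).

\bibitem[Ca]{Ca} M. Cabanes, Local structure of the $p$-blocks of $\tilde S_n$, Math. Z. 198 (1988).

\bibitem[CE1]{CE1} M. Cabanes and M. Enguehard, On fusion in unipotent blocks, Bull. London Math. Soc. 31 (1999).

\bibitem[CE2]{CE2} M. Cabanes and M. Enguehard, On unipotent blocks and their ordinary characters, Invent. Math. 117 (1994).

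\bibitem[CE3]{CE3} M. Cabanes and M. Enguehard, Representation theory of finite reductive groups, Cambridge Univ. Press (2004).

\bibitem[CLSS]{CLSS} A. Cohen, M. Liebeck, J. Saxl, and G. Seitz, The local maximal subgroups of exceptional groups of Lie type, finite and algebraic, Proc. London Math. Soc. 64 (1992).

\bibitem[Atlas]{Atlas} J. Conway, R. Curtis, S. Norton, R. Parker, and R. Wilson, Atlas of finite groups, Oxford Univ. Press (1985).

\bibitem[Cr]{Cr} D. Craven, The theory of fusion systems, Cambridge Univ. Press (2011).

\bibitem[Da]{Da} E. Dade, Block extensions, Illinois J. Math. 17 (1973).

\bibitem[DL]{DL} P. Deligne and G. Lusztig, Representations of reductive groups over finite fields, Ann. of Math. 103 (1976).

\bibitem[DM]{DM} F. Digne and J. Michel, On Lusztig's parametrization of characters of finite groups of Lie type, Ast\'erisque 181--182 (1990).

\bibitem[E1]{E1} M. Enguehard, Sur les $l$-blocs unipotents des groupes r\'eductifs finis quand $l$ est mauvais, J. Algebra 230 (2000).

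\bibitem[E2]{E2} M. Enguehard, Towards a Jordan decomposition of blocks of finite reductive groups, arXiv:1312.0106.

\bibitem[Fe]{Fe} W. Feit, Possible Brauer trees, Illinois J. Math. 28 (1984).

\bibitem[FS]{FS} P. Fong and B. Srinivasan, The blocks of finite classical groups, J. Reine Angew. Math. 396 (1989).

\bibitem[Ge]{Ge} M. Geck, Basic sets of Brauer characters of finite groups of Lie type II, J. London Math. Soc. 47 (1993).

\bibitem[GM]{GM} M. Geck and G. Malle, The character theory of finite groups of Lie type, Cambridge Univ. Press (2020).

\bibitem[GL]{GL} D. Gorenstein and R. Lyons, The local structure of finite groups of characteristic $2$ type, Mem. Amer. Math. Soc. 42 (1983).

\bibitem[GLS3]{GLS3} D. Gorenstein, R. Lyons, and R. Solomon, The classification of the finite simple groups, no.~3, Amer. Math. Soc. (1998).

\bibitem[Gre]{Gre} J. A. Green, Walking around the Brauer tree, J. Austral. Math. Soc. 17 (1974).

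\bibitem[Gri]{Gri} R. Griess, Elementary abelian $p$-subgroups of algebraic groups, Geom. Dedicata 39 (1991).

\bibitem[He]{He} E. Henke, Centralizers of normal subsystems revisited, J. Algebra 511 (2018).

\bibitem[HL]{HL} E. Henke and J. Lynd, Components and realizability of fusion systems, arXiv:2504.19826.

\bibitem[K]{K} R. Kessar, The Solomon system $\calf_{\mathrm{Sol}}(3)$ does not occur as fusion system of a $2$-block, J. Algebra 296 (2006).

\bibitem[KS]{KS} R. Kessar and R. Stancu, A reduction theorem for fusion systems of blocks, J. Algebra 319 (2008).

\bibitem[La]{La} P. Landrock, The non-principal $2$-blocks of sporadic simple groups, Comm. Algebra 6 (1978).

\bibitem[LL]{LL} J. Liao and Y. Liu, Block-exoticity of reduction simple fusion systems on $S(n,p)$, arXiv:2607.10264.

\bibitem[Li]{Li} M. Linckelmann, The block theory of finite group algebras, vols. I--II, Cambridge Univ. Press (2018).

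\bibitem[Ma]{Ma} G. Malle, Die unipotenten Charaktere von ${}^2F_4(q^2)$, Comm. Algebra 18 (1990).

\bibitem[O]{O} B. Oliver, Reduced fusion systems over $2$-groups of sectional rank at most $4$, Mem. Amer. Math. Soc. 239 (2016).

\bibitem[OR]{OR} B. Oliver and A. Ruiz, Simplicity of fusion systems of finite simple groups, Trans. Amer. Math. Soc. 374 (2021).

\bibitem[Ru]{Ru} A. Ruiz, Exotic normal fusion subsystems of general linear groups, J. London Math. Soc. 76 (2007).

\bibitem[RV]{RV} A. Ruiz and A. Viruel, The classification of $p$-local finite groups over the extraspecial group of order $p^3$ and exponent $p$, Math. Z. 248 (2004).

\bibitem[Se1]{Se1} P. Serwene, Block-exoticity of a family of exotic fusion systems, arXiv:1902.05091.

\bibitem[Se2]{Se2} P. Serwene, Reduction theorems for generalised block fusion systems, arXiv:2201.04930.

\bibitem[St]{St} R. Steinberg, Torsion in reductive groups, Adv. Math. 15 (1975).

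\end{thebibliography}

\end{document}
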